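# Gårding inequalities with optimal gain for graded nilpotent Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a pseudo-differential operator of order $m$ with nonnegative symbol on a graded nilpotent Lie group of depth $N$. We show that $\operatorname{Re}\langle Pu,u\rangle\ge -C\|u\|^2_{(m-s)/2}$ for all $s<\gamma_N$, where $\gamma_N\in(0,1]$ solves $\gamma=2\prod_{j=1}^N(1-\gamma/2j)$. The exponent $\gamma_N$ is optimal in every depth and tends to zero. Hence every graded group has a Gårding inequality with a gain, but no gain works for all of them. The proofs treat operators of order zero as superpositions of zoomed Schwartz kernels and adapt the zoom to the flag of ideals of the Lie algebra.

## 1. Introduction

A simply connected Lie group $G$ is graded of depth at most $N$ if its Lie algebra splits as $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_N$ with $[\mathfrak g_i,\mathfrak g_j]\subset\mathfrak g_{i+j}$. Giving the order $j$ to the vectors in $\mathfrak g_j$ leads to dilations and to a scale of Sobolev norms $\|\cdot\|_s$. A standard example is the group $U_{N+1}$ of unipotent upper triangular matrices of size $N+1$, graded by the distance from the diagonal. For $N=2$ this is the Heisenberg group.

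Fischer and Ruzhansky [FR16] constructed a pseudo-differential calculus on graded groups. Its symbols take values in operators, so one can ask what their positivity implies. On $\mathbb R^n$, the sharp Gårding inequality [Hör, LN] says that a nonnegative symbol $\sigma$ of order $m$ satisfies
$$\operatorname{Re}\langle \operatorname{Op}(\sigma)u,u\rangle\ge -C\|u\|_{(m-s)/2}^2\tag{1.1}$$
with $s=1$. We call $s$ the gain. Versions for compact Lie groups were proved in [RT, CFR].

For graded groups, a sharp Gårding inequality is among the properties announced in [FR12]. The version in [FR13] concerns symbols that commute with the spectral measure of a Rockland operator. Elliptic symbols are treated in [CDR]. The closest earlier work is by Benedetto, Fermanian Kammerer and Fischer [BFF]. They prove (1.1) with $s=1$ for positive elliptic symbols, and a semi-classical lower bound for nonnegative smoothing symbols. These results leave open whether nonnegativity alone gives any gain on a general graded group, and how large the gain can be.

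This article answers the first question and determines the best gain in terms of the depth. Let $\gamma_N\in(0,1]$ be the solution of
$$\gamma=2\prod_{j=1}^N\Big(1-\frac{\gamma}{2j}\Big).\tag{1.2}$$
We prove that (1.1) holds for all nonnegative symbols and all $s<\gamma_N$ on every graded group of depth at most $N$. We also prove that it fails for all $s>\gamma_N$ on $U_{N+1}\times\mathbb R$ when $N\geq2$. For instance, $\gamma_3\approx0.815$ and $\gamma_4\approx0.776$, and $\gamma_N\sim 2\log\log N/\log N$. The endpoint $s=\gamma_N$ is not decided here.

A related viewpoint is that of Ewert [Ewe], which builds on work of Debord and Skandalis [DS]. She describes operators of order zero on $G$ as averages of kernels over the zoom action, and she analyses them along a stratification coming from a flag of ideals. We use dyadic sums of zoomed kernels, which resemble these averages, both to decompose a given symbol and to build the counterexample.

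The obstacle to the Euclidean proof is that Littlewood–Paley cut-offs do not commute with symbols, even to leading order. We replace them by cut-offs that zoom at a different speed in each layer $\mathfrak g_j$. The speeds are chosen so that the cut-offs almost commute with all symbols, and (1.2) is the condition under which such a choice exists. Scales attached to a flag also occur in the Melin calculus [Gło]. We combine the cut-offs with the IMS localization formula [CFKS] and the Wick quantization of [BFF].

For optimality, we link two distant frequencies by a path that passes through all layers in turn. Its two ends carry the two halves of a Jaynes–Cummings Hamiltonian [JC], whose symbol is nonnegative but whose quantization is not. The fact that systems behave worse than scalar symbols is familiar from Brummelhuis' counterexample to the Fefferman–Phong inequality [Bru].

Section 2 fixes the calculus and the scales. Section 3 constructs the cut-offs and estimates their commutators. The lower bound is proved in Section 4 and its optimality in Section 5.

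## 2. Graded Lie groups and their calculus

This section recalls what we need from [FR16] and introduces the scales attached to $\gamma_N$.

### 2.1. Symbols

Fix a basis $X_1,\dots,X_n$ of $\mathfrak g$ with $X_r\in\mathfrak g_{w_r}$ and $w_1\le\dots\le w_n\le N$. We identify $G$ with $\mathfrak g$ and write $L\cdot z$ for the dilations. Let $|z|$ be a homogeneous quasi-norm, $Q=\sum w_r$ and $[\alpha]=\sum\alpha_rw_r$. Put
$$\varrho(z)u(x)=u(xz),\qquad \varrho(k)=\int_Gk(z)\varrho(z)\,dz .$$
Elements of $\mathfrak g$ act as left-invariant vector fields.

Fix a positive Rockland operator $\mathcal R$ of degree $\nu$. Set $\langle\mathcal R\rangle=(1+\mathcal R)^{1/\nu}$ and $\|u\|_s=\|\langle\mathcal R\rangle^su\|$. For $k\in\nu\mathbb N$ and $L\ge1$, the norms $\|(1+L^{-\nu}\mathcal R)^{k/\nu}u\|$ and $\sum_{[\alpha]\le k}L^{-[\alpha]}\|X^\alpha u\|$ are equivalent uniformly in $L$ [FR16, Chapter 4]. We call this space $H^k_L$.

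By the Plancherel theorem, a symbol is a family of left-invariant operators $\sigma(x)=\varrho(\kappa_x)$, $x\in G$. Its quantization is $\operatorname{Op}(\sigma)u(x)=(\sigma(x)u)(x)$. Let $\Delta^\alpha\varrho(\kappa)=\varrho(z^\alpha\kappa)$. The Fréchet space $S^m=S^m_{1,0}$ is defined by
$$\sup_x\big\|X_x^\beta\Delta^\alpha\sigma(x)\,\langle\mathcal R\rangle^{[\alpha]-m}\big\|<\infty\qquad\text{for all }\alpha,\beta .$$
The symbol is *nonnegative* if $\sigma(x)\ge0$ for all $x$. We use the following facts from [FR16, Chapter 5].

* Products $S^m\times S^{m'}\to S^{m+m'}$ and adjoints are continuous, and $\langle\mathcal R\rangle^m\in S^m$.
* Operators of order $m$ satisfy $\|\operatorname{Op}(\sigma)u\|_{s-m}\le C\|u\|_s$ for all $s$, with $C$ bounded by a seminorm of $\sigma$.
* The operator $\operatorname{Op}(\sigma)\operatorname{Op}(\sigma')-\operatorname{Op}(\sigma\sigma')$ has order $m+m'-1$, and $\operatorname{Op}(\sigma)^*-\operatorname{Op}(\sigma^*)$ has order $m-1$.

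We also use Hulanicki's theorem [Hul] that $g(\mathcal R)$ has a Schwartz kernel if $g$ is a Schwartz function.

**Definition 2.1.** The group $G$ *has gain* $s\in(0,1]$ if for every $m$ and every nonnegative $\sigma\in S^m$ there is $C$ such that (1.1) holds for all $u\in\mathcal S(G)$.

It suffices to consider $m=0$, as one sees by passing to $\langle\mathcal R\rangle^{-m/2}\sigma\langle\mathcal R\rangle^{-m/2}$.

Below, $\varepsilon>0$ is a small parameter. Implicit constants may depend on $\varepsilon$ and on fixed symbols and cut-off functions, but not on the scales $L$, $\Lambda$, $F$. A constant $C$ in an exponent $C\varepsilon$ does not depend on $\varepsilon$.

### 2.2. Zooms of Schwartz kernels

The zoom action is $k_L(z)=L^Qk(L\cdot z)$. Let $\mathcal S_0(G)$ consist of the Schwartz functions all of whose moments vanish.

**Lemma 2.2.**

1. *The maps $\mathcal S(G)\to S^0$, $k\mapsto\varrho(k_L)$, are equicontinuous for $L\ge1$.*
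2. *Let $\sigma\in S^0$, $g\in C_c^\infty((0,\infty))$ and $L\ge1$. The kernel $K(x,z)$ of $\sigma(x)g(L^{-\nu}\mathcal R)$ satisfies $|X_x^\beta K(x,z)|\lesssim L^Q(1+L|z|)^{-j}$ for all $\beta$ and $j$.*

*Proof.* We have $\Delta^\alpha\varrho(k_L)=L^{-[\alpha]}\varrho((z^\alpha k)_L)$. Moreover, $\|\varrho(k_L)(1+L^{-\nu}\mathcal R)^j\|$ is bounded by a Schwartz seminorm of $k$. This gives (1).

For (2), we may take $\beta=0$. The kernel of $g(\mathcal R)$ lies in $\mathcal S_0(G)$, since $g(\mathcal R)$ is divisible by every power of $\mathcal R$. By the Leibniz rule, $z^\alpha K(x,z)$ is a sum of terms
$$L^{-[\alpha'']}\big(\Delta^{\alpha'}\sigma(x)\,h_L\big)(z^{-1}),\qquad[\alpha']+[\alpha'']=[\alpha],$$
with fixed $h\in\mathcal S_0(G)$. Such an $h$ is a finite sum of derivatives of arbitrarily high order of Schwartz functions [FS, 1.60]. Hence $\|h_L\|_s\lesssim L^{Q/2+s}$ for all real $s$. So each term, as a function of $z^{-1}$, has norm $O(L^{Q/2-[\alpha]})$ in every $H^k_L$. The Sobolev embedding gives $|z^\alpha K(x,z)|\lesssim L^{Q-[\alpha]}$. ∎

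### 2.3. Frequency localization

For $\Lambda\in\{1,2,4,\dots\}$, let $\Pi_\Lambda$ be the spectral projection of $\langle\mathcal R\rangle$ for $[\Lambda,2\Lambda)$.

**Lemma 2.3.** *Let $E$ be bounded and self-adjoint, and let $s>0$. Suppose that $\|E\Pi_\Lambda\|\le C_0\Lambda^{-s}$ for $\Lambda\le\Lambda_0$. Then $|\langle Eu,u\rangle|\lesssim C_0\|u\|^2_{-s/2}$ for all $u$ in the range of $\sum_{\Lambda\le\Lambda_0}\Pi_\Lambda$, uniformly in $\Lambda_0$.*

*Proof.* By self-adjointness, $\|\Pi_{\Lambda'}E\Pi_\Lambda\|\le C_0\max(\Lambda,\Lambda')^{-s}$. The dyadic matrix $(\Lambda\Lambda')^{s/2}\max(\Lambda,\Lambda')^{-s}$ is bounded by the Schur test. ∎

We say that a family of vectors $u$ *has frequency $\Lambda$* if $\|u\|_s\lesssim\Lambda^s$ for every real $s$. Operators that are uniformly bounded on each Sobolev space preserve this property.

For large $\Lambda$, let $\Gamma_\Lambda$ be a sum of $O(\log\Lambda)$ terms $g(L^{-\nu}\mathcal R)$ of a dyadic partition of unity, with $\Lambda^{1-\varepsilon}\lesssim L\lesssim\Lambda^{1+\varepsilon}$. We choose it equal to $1$ where $\mathcal R^{1/\nu}\in[\Lambda^{1-\varepsilon},\Lambda^{1+\varepsilon}]$. If $u$ has frequency $\Lambda$, then $u=\Gamma_\Lambda u+O(\Lambda^{-\infty})$. For $\sigma\in S^0$, Lemma 2.2 gives
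$$\operatorname{Op}(\sigma)\Gamma_\Lambda=\int_GK(\cdot,z)\varrho(z)\,dz,\qquad\int_G\|K(\cdot,z)\|_{C^2}\,|z|^j\,dz\lesssim\Lambda^{-j+(j+1)\varepsilon}.\tag{2.1}$$
Here the $C^2$-norm is taken with respect to left-invariant derivatives.

### 2.4. The critical scales

The right side of (1.2) decreases on $[0,1]$ from $2$ to a number at most $1$. So there is a unique solution $\gamma=\gamma_N\in(0,1]$, and $\gamma_N<1$ for $N\ge2$. For $F\ge1$ and $1\le j\le N$, define
$$L_j=F^{\beta_j},\qquad M_j=L_j^{\,j},\qquad\text{where }\beta_j=\frac1\gamma\prod_{i=2}^j\Big(1-\frac\gamma{2i}\Big).$$

**Lemma 2.4.** *We have $L_1\ge\dots\ge L_N$, $M_1\le\dots\le M_N$ and $L_1^\gamma=F=L_N^{2-\gamma}$. Moreover,*
$$M_{j+d}\le M_jM_d,\qquad M_{j+d}\le M_jL_j^{(1-\gamma/2)d},\tag{2.2}$$
*and the second inequality is an equality for $d=1$.*

*Proof.* The $\beta_j$ decrease, which gives the first inequality in (2.2). Equation (1.2) says that $\beta_N=1/(2-\gamma)$. The remaining claims follow from $(j+1)\beta_{j+1}=j\beta_j+(1-\gamma/2)\beta_j$. ∎

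## 3. Cut-offs along the flag of ideals

In this section we cut off the layer $\mathfrak g_j$ at the scale $M_j$ and show that these cut-offs almost commute with operators of order zero.

Fix $F\ge1$ and put $Y_r=X_r/M_{w_r}$. By (2.2), the structure constants of $\mathfrak g$ in the basis $(Y_r)$ are bounded uniformly in $F$. A *block* is an operator
$$A=\chi_q(-\mathrm iY_q)\,\chi_{q+1}(-\mathrm iY_{q+1})\cdots\chi_n(-\mathrm iY_n)$$
with fixed functions $\chi_r\in C_c^\infty(\mathbb R)$.

**Lemma 3.1.** *For a block $A$ as above, the following hold uniformly in $F$.*

1. *If $B$ is a monomial in $Y_q,\dots,Y_n$, then $BA$ and $AB$ are bounded on $L^2(G)$.*
2. *The operator $A$ is bounded on every Sobolev space.*

*Proof.* The span $\mathfrak h_q$ of $Y_q,\dots,Y_n$ is an ideal. The map $h(a)=\exp(a_qY_q)\cdots\exp(a_nY_n)$ gives coordinates on the corresponding subgroup. Let $\mathcal C_q$ be the class of operators $\int f(a)\varrho(h(a))\,da$ with $f$ in a bounded set of Schwartz functions. These operators are uniformly bounded, and $A\in\mathcal C_q$.

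In these coordinates, the left- and right-invariant vector fields of $Y_q,\dots,Y_n$ are polynomial. Their coefficients are polynomials in the structure constants, so they are bounded. Integration by parts gives (1).

In the same way, a derivation of $\mathfrak h_q$ with bounded matrix induces a polynomial vector field with bounded coefficients. By (2.2), the matrix of $\operatorname{ad}X_r$ on $\mathfrak h_q$ is $O(L_{w_q}^{w_r})$ for every $r$. Therefore
$$[X_r,\mathcal C_q]\subset L_{w_q}^{w_r}\,\mathcal C_q.\tag{3.1}$$

For $L\ge1$, let $H_L^\infty$ be the Fréchet space with the seminorms $L^{-[\alpha]}\|X^\alpha u\|$. We claim that $A$ and $A^*$ are continuous on $H^\infty_L$, uniformly in $F$ and $L$. Write $A=A'A''$, where $A''$ consists of the factors with $L_{w_r}\le L$. Since $L_j$ decreases in $j$, the operator $A''$ is a block or the identity. The claim for $A''$ follows from (3.1).

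Each factor of $A'$ is an average of the translations $\varrho(\exp aY_r)$ against a Schwartz function of $a$. For these indices, $\exp(aY_r)=L^{-1}\cdot\exp(a'X_r)$ with $|a'|\le|a|$. The identity $X\varrho(z)=\varrho(z)\operatorname{Ad}(z^{-1})X$ shows that such translations act on $H_L^\infty$ with bounds polynomial in $a$. This proves the claim.

Apply it to $A$ with $L=\Lambda$ and to $A^*$ with $L=\Lambda'$. We obtain $\|\Pi_{\Lambda'}A\Pi_\Lambda\|\lesssim\min(\Lambda/\Lambda',\Lambda'/\Lambda)^k$ for every $k$, which gives (2). ∎

**Proposition 3.2.** *Let $P\in\operatorname{Op}(S^0)$ and $F\ge\Lambda^{\gamma-2\varepsilon}$. Let $\chi\in C_c^\infty(\mathbb R)$ be constant near $0$, and put $T=\chi(-\mathrm iY_q)$. Suppose that $u=Au'$, where $u'$ has frequency $\Lambda$ and $A$ is a block starting at the index $q+1$ (the identity if $q=n$). Then*
$$\|[T,[T,P]]u\|\lesssim\Lambda^{-\gamma+C\varepsilon}.$$

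*Proof.* Put $Y=Y_q$ and $L=L_{w_q}$. By Lemma 3.1, the vectors $u$, $Tu$, $T^2u$ and $Pu$ have frequency $\Lambda$.

If $L\ge\Lambda^{1+\varepsilon}$, then $T$ acts on vectors of frequency $\Lambda$ as the scalar $\chi(0)$, up to $O(\Lambda^{-\infty})$. So the double commutator is $O(\Lambda^{-\infty})$ on $u$.

Now let $L\le\Lambda^{1+\varepsilon}$. Up to $O(\Lambda^{-\infty})$, we may replace $P$ by $P\Gamma_\Lambda$ and use (2.1). The operator $T$ is a Schwartz average of the unitaries $e^{aY}$, and
$$[e^{aY},B]=\int_0^ae^{(a-t)Y}[Y,B]e^{tY}\,dt .$$
Using this twice gives, for every $k$,
$$\|[T,[T,B]]u\|\lesssim\sup_a\,(1+|a|)^{-k}\,\|\operatorname{ad}_Y^2(B)\,e^{aY}u\| .$$
For $B=f\varrho(z)$ and $Z=\operatorname{Ad}(z^{-1})Y-Y$, we have
$$\operatorname{ad}_Y^2(B)=(Y^2f)\varrho(z)+2(Yf)\varrho(z)Z+f\varrho(z)\big(Z^2+[Y,Z]\big).$$
We estimate the ingredients.

* The vector $Z$ is a combination of the $Y_r$ with $d=w_r-w_q\ge1$. By (2.2), the coefficient of $Y_r$ is $O\big((|z|L^{1-\gamma/2})^d\big)$.
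* The corresponding contribution to $[Y,Z]$ lies in $\mathfrak g_{w_q+w_r}$. Its coefficients in the rescaled basis are bounded by a multiple of
$$|z|^d\,M_{w_q+w_r}M_{w_q}^{-2}\le|z|^dL^{\,d-\gamma w_r/2}\le|z|^dL^{\,d-\gamma},$$
because $w_r\ge2$.
* Each derivative $Y$ that falls on $f$ contributes a factor $M_{w_q}^{-1}\le F^{-1/\gamma}\le\Lambda^{-1+C\varepsilon}$.
* For $r,r'>q$, the vectors $Y_re^{aY}u$ and $Y_rY_{r'}e^{aY}u$ are bounded by a polynomial in $a$. This follows from Lemma 3.1(1) and the bound on the structure constants.

Take $f=K(\cdot,z)$ and integrate in $z$. By (2.1), each power of $|z|$ counts as $\Lambda^{-1}$, up to a total loss $\Lambda^{C\varepsilon}$. So each factor $Z$ contributes $\Lambda^{-\gamma/2}$. Since $d\ge1\ge\gamma$, the term $[Y,Z]$ contributes $\Lambda^{-\gamma}$. All terms are therefore $O(\Lambda^{-\gamma+C\varepsilon})$. ∎

## 4. The lower bound

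Let $\sigma\in S^0$ be nonnegative and $P=\operatorname{Op}(\sigma)$. We approximate $P$ by a positive operator, using the cut-offs of Section 3 to choose the width of a Wick quantization.

### 4.1. Freezing the coefficients

Choose a real $\varphi\in C_c^\infty(G)$ with $\|\varphi\|=1$ and $\varphi(w^{-1})=\varphi(w)$. For $0<\delta\le1$, put $\varphi^\delta(w)=\delta^{-Q/2}\varphi(\delta^{-1}\cdot w)$. The formula $\mathcal Wu(y,x)=\varphi^\delta(y^{-1}x)u(x)$ defines an isometry into $L^2(G\times G)$. Let $\mathbf S$ act on the fibre over $y$ by $\sigma(y)$. As in [BFF], set
$$P_\delta=\mathcal W^*\mathbf S\mathcal W .$$
Then $0\le P_\delta\le\sup_y\|\sigma(y)\|$.

**Lemma 4.1.** *If $u$ has frequency $\Lambda$ and $\Lambda^{-1+\varepsilon}\le\delta\le1$, then*
$$\|(P_\delta-P)u\|\lesssim\Lambda^{C\varepsilon}\big(\delta^2+\delta^{-2}\Lambda^{-2}\big).$$

*Proof.* Let $L\ge\delta^{-1}$. By the Leibniz rule, $\mathcal W$ and $\mathcal W^*$ are uniformly bounded for the $H^k_L$-norms in the variable $x$. By duality, so is $\mathcal W$ for the dual norms. Taking $L=\Lambda$ and $L=\Lambda^{1-\varepsilon}$ gives $(1-\Gamma_\Lambda)\mathcal Wu=O(\Lambda^{-\infty})$.

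Hence we may replace $\sigma$ by $\sigma\Gamma_\Lambda$ in both operators. Then $P_\delta$ has the form (2.1), with $K(x,z)$ replaced by
$$\int_GK(xw^{-1},z)\,\varphi^\delta(w)\,\varphi^\delta(wz)\,dw .$$
Put $f=K(\cdot,z)$ and $\psi=\varphi^\delta(\cdot\,z)-\varphi^\delta$, so that $\|\psi\|\lesssim|z|/\delta$. The difference between this integral and $f(x)$ is
$$-\tfrac12f(x)\|\psi\|^2+\int\big(f(xw^{-1})-f(x)\big)\,\varphi^\delta(w)^2\,dw+\int\big(f(xw^{-1})-f(x)\big)\,\varphi^\delta(w)\,\psi(w)\,dw .$$
In the second term, the linear part of the Taylor expansion vanishes because $\varphi$ is even. So the sum is $O\big(\|f\|_{C^2}(|z|^2\delta^{-2}+\delta^2+|z|)\big)$. Now apply (2.1) and $\Lambda^{-1}\le\delta^2+\delta^{-2}\Lambda^{-2}$. ∎

### 4.2. The Gårding inequality

**Theorem 4.2.** *A graded Lie group of depth at most $N$ has gain $s$ for every $s<\gamma_N$.*

*Proof.* Let $0<\varepsilon\le\gamma/3$ and $F_k=2^{(1+\varepsilon)^k}$ for $k\ge0$. Choose $\theta\in C_c^\infty(\mathbb R)$ with $0\le\theta\le1$ and $\theta=1$ near $0$, such that $\bar\theta=(1-\theta^2)^{1/2}$ is smooth. For $\tau=(k,q)$, let $\theta_\tau$ and $\bar\theta_\tau$ be these functions of $-\mathrm iY_q$, formed with $F=F_k$. We call $k$ the level of $\tau$.

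Fix a large $k_*$ and order the pairs as
$$(k_*,n),\dots,(k_*,1),\ (k_*-1,n),\dots,(0,1).$$
Let $A_\tau$ be the product of all $\theta_{\tau'}$ with $\tau'$ before $\tau$, where later factors stand on the left. Let $A_\infty$ be the product of all of them. With the blocks $E_k=\theta_{k,1}\cdots\theta_{k,n}$, we have
$$A_{k,q}=\theta_{k,q+1}\cdots\theta_{k,n}\,E_{k+1}\cdots E_{k_*}.$$

The IMS formula reads
$$P=\theta_\tau P\theta_\tau+\bar\theta_\tau P\bar\theta_\tau+D_\tau,\qquad D_\tau=\tfrac12[\theta_\tau,[\theta_\tau,P]]+\tfrac12[\bar\theta_\tau,[\bar\theta_\tau,P]].$$
Put $\delta_\tau=F_k^{-1/2}$ and define
$$P_+=\sum_\tau A_\tau^*\,\bar\theta_\tau P_{\delta_\tau}\bar\theta_\tau A_\tau\ \ge0 .$$
Since $\sum_\tau A_\tau^*\bar\theta_\tau^2A_\tau\le1$, the norm of $P_+$ is bounded independently of $k_*$. Iterating the IMS formula gives
$$P_+-P=\sum_\tau A_\tau^*\big(\bar\theta_\tau(P_{\delta_\tau}-P)\bar\theta_\tau-D_\tau\big)A_\tau-A_\infty^*PA_\infty.\tag{4.1}$$
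We claim that
$$\|(P_+-P)\Pi_\Lambda\|\lesssim\Lambda^{-\gamma+C\varepsilon}\qquad\text{whenever }\Lambda^2\le F_{k_*},\tag{4.2}$$
uniformly in $k_*$. We may assume that $\Lambda$ is large. Let $v=\Pi_\Lambda v$ be a unit vector, and split the levels into three ranges.

*High levels.* Suppose that $F_k\ge\Lambda^{2-\gamma+\varepsilon}$. All scales $L_j$ at this level are at least $F_k^{1/(2-\gamma)}$, so $\Lambda/L_j\le F_k^{-c}$ for some $c=c(\varepsilon)>0$. Hence $\theta_\tau$ and $\bar\theta_\tau$ act on $v$ and $Pv$ as $1$ and $0$, up to $O(F_k^{-\infty})$. All factors of $A_\tau$ are contractions, so $A_\tau v=v+O(F_k^{-\infty})$. These levels contribute $O(\Lambda^{-\infty})$ to (4.1). Their factors may also be deleted from all later $A_\tau v$, at the same cost.

*Middle levels.* Let $k_0$ be the largest index with $F_{k_0}\le\Lambda^{\gamma-\varepsilon}$. The levels $k\ge k_0$ that are not high satisfy
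$$\Lambda^{\gamma-2\varepsilon}\le F_k\le\Lambda^{2-\gamma+\varepsilon}.$$
Their number is bounded in terms of $\varepsilon$. After deleting the high levels, $A_\tau$ is thus a product of boundedly many blocks. By Lemma 3.1, the vectors $A_\tau v$ and $\bar\theta_\tau A_\tau v$ then have frequency $\Lambda$.

Proposition 3.2, applied with $\chi=\theta$ and $\chi=\bar\theta-1$, bounds $D_\tau A_\tau v$ by $\Lambda^{-\gamma+C\varepsilon}$. Lemma 4.1 gives the same bound for $(P_{\delta_\tau}-P)\bar\theta_\tau A_\tau v$, because
$$\delta_\tau^2\le\Lambda^{-\gamma+2\varepsilon},\qquad\delta_\tau^{-2}\Lambda^{-2}\le\Lambda^{-\gamma+\varepsilon},\qquad\delta_\tau\ge\Lambda^{-1+\varepsilon}.$$

*Low levels.* Put $L=F_{k_0}^{1/\gamma}\le\Lambda^{1-\varepsilon}$. By Lemma 3.1(1), the operator $E_{k_0}(1+L^{-\nu}\mathcal R)^j$ is uniformly bounded for each $j$. So $E_{k_0}$ maps vectors of frequency $\Lambda$ to $O(\Lambda^{-\infty})$. Therefore $A_\infty v$ and all $A_\tau v$ with $k<k_0$ are $O(\Lambda^{-\infty})$. There are only $O(\log\log\Lambda)$ such terms. This proves (4.2).

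As $\sigma$ is self-adjoint, $P-\operatorname{Re}P$ has order $-1$. So (4.2) also holds for the self-adjoint operator $P_+-\operatorname{Re}P$. Let $u$ have bounded spectral support for $\mathcal R$, and take $k_*$ large. For small $\varepsilon$, Lemma 2.3 and $P_+\ge0$ give
$$\operatorname{Re}\langle Pu,u\rangle\ge-C'\|u\|^2_{-(\gamma-C\varepsilon)/2},$$
with $C'$ independent of $u$. Such $u$ are dense in $L^2(G)$, and $\varepsilon$ is arbitrarily small. ∎

## 5. Optimality of the gain

In this section, $N\ge2$ and $G=U\times\mathbb R$ with $U=U_{N+1}$. This group is stratified of step $N$. We take the sub-Laplacian as $\mathcal R$. Let $t$ be the coordinate on $\mathbb R$ and $\eta=-\mathrm i\partial_t$.

Number the rows and columns by $0,\dots,N$. In terms of the matrix units, we now write
$$Y_i=E_{0i},\qquad X_{ij}=-E_{ij}\quad(1\le i<j\le N),\qquad X_i=X_{i,i+1}.$$
The weight of $Y_i$ is $i$, and the weight of $X_{ij}$ is $j-i$. The self-adjoint operators $l_i=-\mathrm iY_i$ commute. In every unitary representation,
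$$[X_{ij},f(l)]=(l_j\partial_if)(l)\qquad\text{for }f\in C_c^\infty(\mathbb R^N).\tag{5.1}$$
We say that $f$ is *at scale $\Lambda$* if $f(l)=f_1(l_1/\Lambda,\dots,l_N/\Lambda^N)$ with $f_1$ in a bounded subset of $C_c^\infty(\mathbb R^N)$.

### 5.1. Reduction to a representation

For a unitary representation $\pi$ of $U$, let $\varpi$ be its tensor product with the regular representation of $\mathbb R$. It acts on $L^2(\mathbb R,\mathcal H_\pi)$, and we define Sobolev norms there using $\varpi(\mathcal R)$. Consider symbols of the form
$$\sigma=\sum_jf_j(t)\varrho(k_j),\qquad f_j\in C_c^\infty(-1,1),\quad k_j\in\mathcal S(G),\tag{5.2}$$
where the sum is finite. Put $\operatorname{Op}_\pi(\sigma)=\sum_jf_j(t)\varpi(k_j)$.

**Lemma 5.1.** *Suppose that $G$ has gain $s$. Then there is a continuous seminorm $\|\cdot\|_*$ on $S^0$ such that*
$$\operatorname{Re}\langle\operatorname{Op}_\pi(\sigma)u,u\rangle\ge-\|\sigma\|_*\,\|u\|^2_{-s/2}$$
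*for all nonnegative $\sigma$ of the form (5.2), all $\pi$, and all $u$ with compact support in $(-1,1)$.*

*Proof.* Let $\|\cdot\|_{(j)}$ be increasing norms that define the topology of $S^0$. Suppose that the claim fails for the regular representation. Then there are nonnegative $\sigma_j$ with $\|\sigma_j\|_{(j)}\le2^{-j}$, and $u_j\in C_c^\infty(U\times(-1,1))$, such that
$$\operatorname{Re}\langle\operatorname{Op}(\sigma_j)u_j,u_j\rangle<-j\|u_j\|_{-s/2}^2 .$$
Translate $\sigma_j$ and $u_j$ by $2j$ in $t$. The sum $\sigma$ of the translated symbols is a nonnegative element of $S^0$. It agrees with $\sigma_j$ on the support of $u_j$, so it violates (1.1).

Hence the claim holds for the regular representation. For real $\chi\in C_c^\infty(-1,1)$, the operator
$$\chi(t)\big(\operatorname{Re}\operatorname{Op}(\sigma)+\|\sigma\|_*\langle\mathcal R\rangle^{-s}\big)\chi(t)$$
is therefore a positive element of $\mathbb K(L^2\mathbb R)\otimes C^*_r(U)$. Since $U$ is amenable, we may apply $\mathrm{id}\otimes\pi$ to it. ∎

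### 5.2. A two-by-two system

Let $\Sigma_1=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $\Sigma_2=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Put
$$H(y,b)=(y+\Sigma_1)^2+(b+\Sigma_2)^2-1 .$$

**Lemma 5.2.** *If $y$ is a real number and $b$ is a self-adjoint operator, then $H(y,b)\ge0$. If $y$ is the coordinate on $\mathbb R$ and $b=-\frac{\mathrm i}2\partial_y$, then $\langle H(y,b)\psi,\psi\rangle\le-\frac1{20}$ for some unit vector $\psi\in C_c^\infty(\mathbb R,\mathbb C^2)$.*

*Proof.* In the first case, $H(y,b)=(y\Sigma_1+b\Sigma_2+1)^2$.

In the second case, put $\mathsf a=y+\mathrm ib$, so that $[\mathsf a,\mathsf a^*]=1$. A constant unitary change of basis in $\mathbb C^2$ turns $H$ into
$$\begin{pmatrix}\mathsf a^*\mathsf a+\frac32&2\mathsf a^*\\2\mathsf a&\mathsf a^*\mathsf a+\frac32\end{pmatrix}.$$
Let $h_0$ be the normalized vacuum and $h_1=\mathsf a^*h_0$. The expectation in the unit vector $(\frac35h_1,-\frac45h_0)$ is $-\frac3{50}$. Approximate this vector by compactly supported ones. ∎

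### 5.3. Transport between two scales

Let $F$ be large, and let $L_j$, $M_j$ be as in Lemma 2.4. Put $r=|l_1|$. For $2\le i<N$, choose positive smooth functions $c_i(r)$ with the following properties, uniformly in $F$:

* $c_i$ is constant on $(0,2L_N]$ and on $[L_i,\infty)$;
* $c_i(r)$ is comparable to $\min(r,L_i)^i$ for $r\ge L_N/4$;
* $(r\partial_r)^k\log c_i$ is bounded for each $k\ge1$.

Let $c_N=M_N$ and $p_i=l_i/c_i(r)$. The *tube* is the set where $l_1\ne0$ and $\frac12\le p_i\le2$ for $2\le i\le N$. It has two halves, according to the sign of $l_1$. Put $\kappa_1=1$, $\kappa_i=rc_i'/c_i$ for $i\geq2$, and
$$W=\sum_{i<N}\kappa_il_i\partial_i,\qquad J=r\,c_2\cdots c_{N-1},\qquad h=(r^\gamma/J)^{1/2}.$$
Then
$$Wr=r,\qquad Wp_i=0,\qquad\operatorname{div}W+2W\log h=\gamma.\tag{5.3}$$
On the tube, we lift $W-W\log h$ to the operator
$$D=\sum_{i<N}\kappa_i\frac{l_i}{l_{i+1}}X_i-W\log h .$$

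The coefficients of $D$ can be large, so we rescale it on each dyadic shell. Let $\Lambda$ run through the numbers $2^kL_N\in[L_N,L_1]$, and let $j=j(\Lambda)$ be the largest index $j<N$ with $L_j\ge\Lambda/2$. Choose $\psi_\Lambda\ge0$ at scale $\Lambda$, equal to $1$ on the part of the tube where $\Lambda\le r\le4\Lambda$. We require that $\Lambda/2\le r\le8\Lambda$ and $l_i\gtrsim\Lambda^i$ for $2\le i\le j$ on its support. There, $\kappa_i=0$ for $i>j$. Define
$$B_\Lambda=\psi_\Lambda\,\frac{l_{j+1}}{\Lambda^{j+1}}\,D=f_0(l)+\sum_{i\le j}f_i(l)\,\frac{X_i}{\Lambda}.\tag{5.4}$$
The denominator $l_{j+1}$ cancels, so all $f_i$ are at scale $\Lambda$.

Next we define the operators at the two ends. Choose a real $\omega_0\in C_c^\infty(1,2)$ with $\omega_0(3-x)=\omega_0(x)$ and $\int\omega_0^2=1$. Put $\omega(x)=x^{1/2}\omega_0(x)$. Let $\Phi(p_2,\dots,p_N)$ be smooth with values in $[0,1]$, supported in $(\frac12,2)^{N-1}$ and equal to $1$ on $[\frac23,\frac32]^{N-1}$. For $L_N\le\lambda\le L_1$, set
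$$m_\lambda^\pm=1_{\pm l_1>0}\;\omega(r/\lambda)\,r^{-\gamma/2}\,\Phi(p).$$
With $g=L_N^{-1}\cdot\exp(-3X_{1N})$ and the largest $\Lambda_1$ among the $\Lambda$, put
$$e_+=m_{L_N}^+,\qquad e_-=\varrho(g)\,m_{L_N}^-,\qquad a_\pm=1_{\pm l_1>0}\;\omega(r/L_1)\,r^{-\gamma/2}\,\psi_{\Lambda_1}.$$
The functions $L_N^{\gamma/2}m^\pm_{L_N}$ are at scale $L_N$. The functions $F^{1/2}a_\pm$ are at scale $L_1$, and $a_\pm\ge m^\pm_{L_1}$.

**Lemma 5.3.** *For all $u\in\mathcal S(G)$,*
$$\|e_\pm u\|\le\|a_\pm u\|+C\sum_\Lambda\|B_\Lambda u\| .$$

*Proof.* Write $m=m_\lambda^\pm$. The $X_i$ are skew-symmetric, so (5.1) and (5.3) give
$$2\operatorname{Re}\langle m^2Du,u\rangle=-\big\langle(W(m^2)+\gamma m^2)u,u\big\rangle=\lambda\partial_\lambda\|mu\|^2 .$$
Hence
$$\|m_{L_N}^\pm u\|\le\|m^\pm_{L_1}u\|+\int_{L_N}^{L_1}\|m_\lambda^\pm Du\|\,\frac{d\lambda}\lambda .$$
Let $\Lambda\le\lambda\le2\Lambda$ and $j=j(\Lambda)$. By Lemma 2.4, $M_{j+1}=L_j^{j+1-\gamma/2}\gtrsim\Lambda^{j+1-\gamma/2}$. On the support of $m_\lambda^\pm$, we therefore have $\psi_\Lambda=1$ and
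$$\frac{l_{j+1}}{\Lambda^{j+1}}\gtrsim\min\Big(1,\frac{M_{j+1}}{\Lambda^{j+1}}\Big)\gtrsim\Lambda^{-\gamma/2}\gtrsim|m^\pm_\lambda| .$$
So $\|m_\lambda^\pm Du\|\lesssim\|B_\Lambda u\|$. Finally, $\|e_\pm u\|=\|m^\pm_{L_N}u\|$ and $\|m^\pm_{L_1}u\|\le\|a_\pm u\|$. ∎

This inequality is attained in the following representation $\pi$ of $U$. It acts on $L^2(\mathbb R^{N-1})$, where $l_1,\dots,l_{N-1}$ are the coordinates, $l_N=M_N$ and $X_{ij}=l_j\partial_i$.

Let $\chi(r)$ be equal to $1$ on $[L_N/2,8L_1]$ and supported in $[L_N/4,16L_1]$, with all $(r\partial_r)^k\chi$ uniformly bounded. Let $\phi\in C_c^\infty((\frac23,\frac32)^{N-2})$ have $L^2$-norm one; for $N=2$, take $\phi=1$. Put
$$v_\pm=1_{\pm l_1>0}\;\chi(r)\,h(r)\,\phi(p_2,\dots,p_{N-1}).$$

**Lemma 5.4.** *In the representation $\pi$, we have $B_\Lambda v_\pm=0$, $e_\pm v_\mp=a_\pm v_\mp=0$ and $\|a_\pm v_\pm\|=1$. Moreover, $e_+v_+=e_-v_-$ is a unit vector.*

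*Proof.* In $\pi$, we have $D=W-W\log h$. By (5.3), it annihilates $v_\pm$ where $\chi=1$. This gives the first claim, and the second follows from the supports.

On each half of the tube, Lebesgue measure is $J\,\frac{dr}r\,dp$. Hence
$$\|m_\lambda^\pm v_\pm\|^2=\int\omega(x)^2\,\frac{dx}x=1 ,$$
and $a_\pm v_\pm=m^\pm_{L_1}v_\pm$.

The $c_i$ are constant for $r\le2L_N$. So $m^\pm_{L_N}v_\pm$ equals $1_{\pm l_1>0}\,\omega_0(r/L_N)$ times a function of $l_2,\dots,l_{N-1}$ that does not depend on the sign. The operator $\pi(g)$ substitutes $l_1-3L_N$ for $l_1$. The symmetry of $\omega_0$ gives $e_-v_-=e_+v_+$. ∎

### 5.4. The counterexample

**Theorem 5.5.** *For $N\ge2$, the group $U_{N+1}\times\mathbb R$ does not have gain $s$ for any $s>\gamma_N$.*

*Proof.* Suppose that it has gain $s\in(\gamma,1]$, and let $\|\cdot\|_*$ be as in Lemma 5.1.

*The symbol.* Choose a dyadic family of $O(\log F)$ functions $\zeta_\Lambda$ with $L_N\lesssim\Lambda\lesssim L_1$, whose sum is $1$ on the supports of $v_\pm$. Choose $\tilde\zeta_\Lambda$ equal to $1$ on the support of $\zeta_\Lambda$. We take both at scale $\Lambda$ and supported where $r$ is comparable to $\Lambda$. With $\theta\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, put
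$$\mathcal T=\sum_\Lambda\tilde\zeta_\Lambda\,\theta(\Lambda^{-2-2\varepsilon}\mathcal R)\,\zeta_\Lambda .$$
Let $y=F^{1/2}t$, $b=\frac12F^{-1/2}\eta$, and let $e$ be the column $(e_+,e_-)$. Fix a real $\chi_0\in C_c^\infty(-1,1)$ equal to $1$ near $0$. For a large constant $C_1$, define
$$\sigma(t)=\chi_0(t)^2\,\mathcal T^*\Big(\sum_\pm(y\pm1)^2a_\pm^2+e^*\big((b+\Sigma_2)^2-\tfrac{99}{100}\big)e+C_1\log F\sum_\Lambda B_\Lambda^*B_\Lambda\Big)\mathcal T .$$
This is a symbol of the form (5.2).

*It is nonnegative.* Fix $t$, so that $y$ is a number. Let $\bar y$ be the point of $[-2,2]$ closest to $y$. Then $(y\pm1)^2\ge(\bar y\pm1)^2$ and $(\bar y\pm1)^2\le9$. For $u\in\mathcal S(G)$, Lemma 5.3 and the Cauchy–Schwarz inequality give
$$\|a_\pm u\|^2\ge\big(1-\tfrac1{900}\big)\|e_\pm u\|^2-C_2\log F\sum_\Lambda\|B_\Lambda u\|^2 .$$
Take $C_1=18C_2$. The quadratic form of the large bracket at $u$ is then at least $\langle H(\bar y,b)eu,eu\rangle$. This is nonnegative by Lemma 5.2.

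*Its size.* Since $F^{1/2}L_N^{\gamma/2}=L_N$, we have $be_\pm=\frac12(\eta/L_N)\,L_N^{\gamma/2}e_\pm$. Consider the operators
$$F^{1/2}a_\pm\mathcal T,\qquad e_\pm\mathcal T,\qquad be_\pm\mathcal T,\qquad B_\Lambda\mathcal T .$$
In each of them only boundedly many terms of $\mathcal T$ survive, all of comparable scales $\Lambda$.

Undo the zoom by $\Lambda$ in such a term. The kernel of $\theta(\Lambda^{-2\varepsilon}\mathcal R)$ has Schwartz seminorms $O(\Lambda^{C\varepsilon})$, where $C$ depends only on the seminorm. The other factors are vector fields, translations by elements of a bounded set, and convolutions with bounded families of Schwartz functions on $\exp(\operatorname{span}\{Y_i\})$. They act equicontinuously on $\mathcal S(G)$.

By Lemma 2.2(1), each $S^0$-seminorm of the operators above is $O(F^{C\varepsilon})$. As $(y\pm1)^2=F(t\pm F^{-1/2})^2$ and there are $O(\log F)$ terms, we obtain
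$$\|\sigma\|_*\lesssim F^{C\varepsilon}.\tag{5.5}$$

*The test vector.* Let $\psi=(\psi_+,\psi_-)$ be as in Lemma 5.2, and put
$$u=F^{1/4}\sum_\pm\psi_\pm(F^{1/2}t)\,v_\pm\in L^2(\mathbb R,\mathcal H_\pi).$$
Since $h^2J=r^\gamma$, we have $\|\zeta_\Lambda u\|\lesssim\Lambda^{\gamma/2}$.

On the support of $\zeta_\Lambda u$, we have $|l_i|\lesssim\Lambda^i$. A derivative $\partial_i$ costs a factor $\min(\Lambda,L_i)^{-i}$, so $X_{ij}=l_j\partial_i$ costs at most $\Lambda^{j-i}$. A derivative $\partial_t$ costs $F^{1/2}\le L_N\lesssim\Lambda$. Hence
$$\|\varpi(\mathcal R)^k\zeta_\Lambda u\|\lesssim\Lambda^{2k+\gamma/2}\qquad\text{for all }k.$$
The spectral theorem gives $\mathcal Tu=u+O(F^{-\infty})$, also after applying a vector field of weight one. The same holds for $tu$ and $t^2u$.

All coefficients in $\sigma$ grow at most polynomially in $F$. So we may drop $\mathcal T$ when evaluating the quadratic form at $u$, at the cost $O(F^{-\infty})$. In the variable $y$, we have $b=-\frac{\mathrm i}2\partial_y$. Lemmas 5.4 and 5.2 therefore give, for large $F$,
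$$\operatorname{Re}\langle\operatorname{Op}_\pi(\sigma)u,u\rangle=\langle H(y,b)\psi,\psi\rangle+\tfrac1{100}+O(F^{-\infty})\le-\tfrac1{30}.\tag{5.6}$$

On the other hand, $l_1$ has weight one and $|l_1|$ is comparable to $\Lambda$ on the support of $\zeta_\Lambda$. So $\|\zeta_\Lambda u\|_{-1}\lesssim\Lambda^{-1}\|\zeta_\Lambda u\|$. By interpolation,
$$\|u\|_{-s/2}\le\sum_\Lambda\|\zeta_\Lambda u\|_{-s/2}\lesssim\sum_\Lambda\Lambda^{(\gamma-s)/2}\lesssim L_N^{(\gamma-s)/2}.$$
Combining this with Lemma 5.1, (5.5) and (5.6), we get
$$1\lesssim F^{\,C\varepsilon-(s-\gamma)/(2-\gamma)} .$$
For small $\varepsilon$, this fails as $F\to\infty$. ∎

**Corollary 5.6.** *The supremum of the gains that hold on all graded Lie groups of depth at most $N$ is $\gamma_N$. The same is true for stratified groups of step at most $N$. Moreover, $\gamma_N\sim2\log\log N/\log N$. In particular, for every $s>0$ there is a stratified group that does not have gain $s$.*

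*Proof.* For $N\ge2$, the first two statements are Theorems 4.2 and 5.5. For $N=1$ they follow from Theorem 4.2, since $\gamma_1=1$. Taking logarithms in (1.2) gives
$$\log(2/\gamma_N)=\tfrac12\gamma_N\log N+O(1),$$
which implies the asymptotics. ∎

## References

[BFF] L. Benedetto, C. Fermanian Kammerer and V. Fischer, *Wick-quantization on groups and application to Gårding inequalities*, arXiv:2307.15352.

[Bru] R. Brummelhuis, *A counterexample to the Fefferman–Phong inequality for systems*, C. R. Acad. Sci. Paris Sér. I 310 (1990), 95–98.

[CDR] D. Cardona, J. Delgado and M. Ruzhansky, *Analytic functional calculus and Gårding inequality on graded Lie groups with applications to diffusion equations*, arXiv:2111.07469.

[CFR] D. Cardona, S. Federico and M. Ruzhansky, *Subelliptic sharp Gårding inequality on compact Lie groups*, Pure Appl. Anal. 6 (2024), 455–485.

[CFKS] H. L. Cycon, R. G. Froese, W. Kirsch and B. Simon, *Schrödinger operators*, Springer, 1987.

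[DS] C. Debord and G. Skandalis, *Adiabatic groupoid, crossed product by $\mathbb R_+^*$ and pseudodifferential calculus*, Adv. Math. 257 (2014), 66–91.

[Ewe] E. Ewert, *Pseudo-differential extension for graded nilpotent Lie groups*, arXiv preprint, 2020.

[FR12] V. Fischer and M. Ruzhansky, *A pseudo-differential calculus on graded nilpotent Lie groups*, arXiv:1209.2621.

[FR13] V. Fischer and M. Ruzhansky, *Lower bounds for operators on graded Lie groups*, C. R. Math. Acad. Sci. Paris 351 (2013), 13–18.

[FR16] V. Fischer and M. Ruzhansky, *Quantization on nilpotent Lie groups*, Progress in Mathematics 314, Birkhäuser, 2016.

[FS] G. B. Folland and E. M. Stein, *Hardy spaces on homogeneous groups*, Princeton University Press, 1982.

[Gło] P. Głowacki, *The Melin calculus for general homogeneous groups*, Ark. Mat. 45 (2007), 31–48.

[Hör] L. Hörmander, *Pseudo-differential operators and non-elliptic boundary problems*, Ann. of Math. 83 (1966), 129–209.

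[Hul] A. Hulanicki, *A functional calculus for Rockland operators on nilpotent Lie groups*, Studia Math. 78 (1984), 253–266.

[JC] E. T. Jaynes and F. W. Cummings, *Comparison of quantum and semiclassical radiation theories with application to the beam maser*, Proc. IEEE 51 (1963), 89–109.

[LN] P. D. Lax and L. Nirenberg, *On stability for difference schemes; a sharp form of Gårding's inequality*, Comm. Pure Appl. Math. 19 (1966), 473–492.

[RT] M. Ruzhansky and V. Turunen, *Sharp Gårding inequality on compact Lie groups*, J. Funct. Anal. 260 (2011), 2881–2901.
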